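\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\tilde{O}}
\newcommand{\Bun}{\mathcal{B}}

\title{Portable pointers and their applications\\ to name-independent routing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Consider a weighted undirected graph whose $n$ vertices carry arbitrary names. In name-independent routing the source knows only the name of the destination. Stretch $3$ is possible with tables of $\Ot(\sqrt n)$ bits, but the optimal stretch for polynomially smaller tables has remained unknown. We develop two techniques for this problem. The first extends the waypoint sequences of Roditty and Tov to \emph{portable pointers}: once every vertex holds $\Ot(n^{1/k})$ bits, any two vertices are joined by a $(1+\eps)$-stretch route whose description has $O(\log^2 n)$ bits and may be stored anywhere. The second arranges such pointers into load-balanced directories for all distance scales at once. For fixed $k$ and $\eps$, and with no dependence on the edge weights, we obtain:
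\begin{itemize}
\item A name-independent scheme with stretch $7+\eps$ and $\Ot(n^{1/3})$ bits at each vertex. The best earlier stretch that we know of for this size is $31$. We also prove that stretch below $7$ requires $n^{1/2-o(1)}$ bits. Thus $7$ is the optimal stretch, up to $\eps$, for every table size $\Ot(n^\alpha)$ with $1/3\le\alpha<1/2$.
\item A name-independent scheme with stretch $2^k-1+\eps$ and $\Ot(n^{1/k})$ bits at each vertex.
\item For $k\ge3$, name-independent schemes with $\Ot(n^{1/k})$ bits at each vertex and stretch $8k/\ln2-8\approx11.54k-8$, or expected stretch $8k-5$. For weighted graphs the best known leading terms were $25.6k$ and $14.62k$, respectively, by Chechik, Kadria, Lifshitz and Roditty [2026], with tables that grow with the aspect ratio.
\end{itemize}
\end{abstract}

\section{Introduction}

A \emph{compact routing scheme} equips each vertex of a network with a small table, so that messages can be forwarded by local decisions. Its \emph{stretch} is the largest ratio between the length of a route and the distance between its endpoints. The tradeoff between stretch and space goes back to Peleg and Upfal~\cite{PU}. Awerbuch, Bar-Noy, Linial and Peleg~\cite{ABLP} separated two versions of it. A \emph{labeled} scheme chooses the addresses of the vertices and can write routing information into them. A \emph{name-independent} scheme has to work with names fixed by an adversary.

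Thorup and Zwick~\cite{TZ01} gave a labeled scheme with stretch $4k-5$ and tables of size $\Ot(n^{1/k})$. For $k=2$ the stretch is $3$. Abraham, Gavoille, Malkhi, Nisan and Thorup~\cite{AGMNT} reached the same stretch and size without labels. This is optimal, so with tables of size $\Ot(\sqrt n)$ name independence costs nothing.

The picture for smaller tables is much less clear. Roditty and Tov~\cite{RT} showed that labeled routing with stretch $5+\eps$ needs only $\Ot(n^{1/3}\log D)$ bits per vertex, where $D$ is the ratio of the largest distance to the smallest one. Without labels, Arias, Cowen, Laing, Rajaraman and Taka~\cite{ACLRT} obtained stretch $1+(2k-1)(2^k-2)$ with tables of size $\Ot(n^{1/k})$. This is $31$ for $k=3$. Abraham, Gavoille and Malkhi obtained stretch $O(k)$, first with a factor $\log D$ in the space~\cite{AGM04} and later without it~\cite{AGMub}. They also proved that stretch below $2k+1$ requires $\Omega((n\log n)^{1/k})$ bits~\cite{AGMlb}. For tables of size $\Ot(n^{1/3})$ this excludes only stretch below $5$.

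Very recently, Chechik, Kadria, Lifshitz and Roditty~\cite{CKLR} reduced the constant in the $O(k)$ bound, which they evaluate as $96$ for the scheme of~\cite{AGM04}. In unweighted graphs they achieve stretch about $11.54k-2.54$. If the source may flip coins, they achieve expected length about $(8k-1.56)d+2k-2$ between vertices at distance $d$. In weighted graphs their leading terms rise to $25.6k$ and $14.62k$, and their tables grow by a factor $\log D$. They also have better bounds when only the average table size is limited. In this paper every table is limited.

A basic question is therefore open. What is the smallest stretch at which name-independent tables can be polynomially smaller than $\sqrt n$, and is it larger than for labeled routing?

We show that the answer is $7$. There is a scheme with stretch $7+\eps$ and tables of size $\Ot(n^{1/3})$, and every scheme with stretch below $7$ needs tables of size $n^{1/2-o(1)}$. The lower bound uses graphs with $D\le7$. Together with~\cite{RT}, it shows that for stretch strictly between $5$ and $7$, name independence raises the table size by a polynomial factor.

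For general $k$ we bring the leading terms for weighted graphs down to $11.54k$ and $8k$, and we remove the dependence on $D$. These are the leading terms that~\cite{CKLR} achieves for unweighted graphs. In that special case our gain is in the lower order terms, and in the removal of the additive $2k-2$. Table~\ref{T-1} lists the bounds.

\begin{table}[t]
\centering
\renewcommand{\arraystretch}{1.2}
\small
\begin{tabular}{|l|c|c|c|}
\hline
Reference & Graph & Stretch & Table size\\
\hline\hline
Abraham et al.~\cite{AGMNT} & Weighted & $3$ & $\Ot(n^{1/2})$\\ \hline
Arias et al.~\cite{ACLRT} & Weighted & $31$ & $\Ot(n^{1/3})$\\ \hline
Chechik et al.~\cite{CKLR} & Unweighted & $\approx11.54k-2.54$ & $\Ot(n^{1/k})$\\ \hline
Chechik et al.~\cite{CKLR} & Unweighted & $\approx(8k-1.56,\,2k-2)\ ^\star$ & $\Ot(n^{1/k})$\\ \hline
Chechik et al.~\cite{CKLR} & Weighted & $25.6(1+\eps)^2k+O(1)$ & $\Ot(n^{1/k}\log D)$\\ \hline
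Chechik et al.~\cite{CKLR} & Weighted & $\approx14.62(1+\eps)^2k+O(1)\ ^\star$ & $\Ot(n^{1/k}\log D)$\\
\hline\hline
{\bf Theorem~\ref{T-prefix}} & Weighted & $7+\eps$ & $\Ot(n^{1/3})$\\ \hline
{\bf Theorem~\ref{T-lower}} & Weighted & below $7$ & at least $n^{1/2-o(1)}$\\ \hline
{\bf Theorem~\ref{T-prefix}} & Weighted & $15+\eps$ & $\Ot(n^{1/4})$\\ \hline
{\bf Theorem~\ref{T-det}} & Weighted & $\approx11.54k-8$ & $\Ot(n^{1/k})$\\ \hline
{\bf Theorem~\ref{T-rand}} & Weighted & $8k-5\ ^\star$ & $\Ot(n^{1/k})$\\ \hline
\end{tabular}
\caption{Name-independent routing with a bound on every table. A star marks expected stretch, and $(\alpha,\beta)$ means length at most $\alpha d+\beta$.}\label{T-1}
\end{table}

Our starting point is the main idea of Roditty and Tov~\cite{RT}. A shortest path either can be covered by a few jumps inside vertex vicinities, or passes close to a landmark. In both cases a short list of waypoints describes a $(1+\eps)$-stretch route, and the vertices on the route store nothing for this particular pair. Our first technique applies this alternative on every level of the Thorup--Zwick hierarchy. The induction is the one by which Huang and Pettie~\cite{HP} and Elkin and Neiman~\cite{EN} show that this hierarchy yields a hopset, and we claim no novelty for it. Our observation is that the resulting list acts as a pointer between \emph{arbitrary} vertices, and only the vertex that keeps it pays for it. A directory of names may then be laid out in the shortest path metric, with no regard to the edges of the graph.

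Our second technique uses this freedom. It grows trees of pointers of bounded degree. If many different trees come close to one destination, their leaves are regrouped into fewer trees. If no destination is close to many trees, then each tree can afford to list all the names near it. The reduction in the number of trees is in the spirit of the clustering of Baswana and Sen~\cite{BS}. To avoid a factor $\log D$ we separate sparse and dense scales, following~\cite{AGMub}, and use packings of balls, following Konjevod, Richa and Xia~\cite{KRX}.

Two limitations should be stated. We do not determine the optimal stretch for $k\ge4$. Also, a pointer consists of $(k/\eps)^{O(k)}$ waypoints, so our bounds are meant for fixed $k$ and $\eps$.

Section~\ref{S-prel} collects the tools that we use, and Section~\ref{S-tech} develops the two techniques. Section~\ref{S-small} contains the scheme with stretch $7+\eps$ and the lower bound. Section~\ref{S-gen} contains the schemes with stretch linear in $k$.

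\section{Preliminaries}\label{S-prel}

The graph $G=(V,E)$ is connected and undirected. It has $n$ vertices and positive real edge weights, and $d$ denotes its distance function. Let $B(u,r)=\{v\mid d(u,v)\le r\}$ and $B(K,r)=\bigcup_{u\in K}B(u,r)$. Let $N(u,\ell)$ consist of the $\ell$ vertices nearest to $u$, with ties broken arbitrarily, and let $N(u,\ell)=V$ for $\ell\ge n$. The \emph{radius} of $N(u,\ell)$ is the largest distance from $u$ to one of its members.

The vertices have distinct names of $O(\log n)$ bits. Names and port numbers are fixed before the preprocessing. A vertex that holds a message sees its own table, the name of the destination, the header and the incoming port. It may rewrite the header, and it chooses an outgoing port. The table of a vertex includes its own name. The parameters $k\ge2$ and $\eps>0$ are constants, $\Ot(\cdot)$ hides factors polylogarithmic in $n$, and we assume that $n$ is sufficiently large.

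Given sets $V=A_0\supseteq A_1\supseteq\dots\supseteq A_k=\emptyset$, the \emph{bunch} of $x$ and the \emph{cluster} of $w$ are
\[
\Bun(x)=\bigcup_{i<k}\{w\in A_i\setminus A_{i+1}\mid d(x,w)<d(x,A_{i+1})\},\qquad C(w)=\{x\mid w\in\Bun(x)\},
\]
where $d(x,\emptyset)=\infty$. The definition implies that
\begin{equation}\label{E-bunch}
w\in A_i\ \text{ and }\ w\notin\Bun(x)\quad\Longrightarrow\quad d(x,A_{i+1})\le d(x,w).
\end{equation}

\begin{lemma}[Bunches~\cite{TZ05}]\label{L-bunch}
The sets $A_i$ can be chosen so that $A_{k-1}\ne\emptyset$ and every bunch has size $\Ot(n^{1/k})$. For all $x$ and $i<k$ there is a vertex $p_i(x)\in A_i\cap\Bun(x)$ with $d(x,p_i(x))=d(x,A_i)$. For every $w$ there is a tree $T(w)$ of shortest paths from $w$ whose vertex set is $C(w)$.
\end{lemma}

\begin{lemma}[Tree routing~\cite{TZ01,FG}]\label{L-tree}
The vertices of a tree with fixed ports can be given labels and tables of $O(\log^2n)$ bits, so that a message that carries the label of its destination follows the tree path to it.
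\end{lemma}

The next lemma follows by repeatedly picking the element that lies in the most sets not yet hit.

\begin{lemma}[Hitting set]\label{L-hit}
Any $n$ or fewer subsets of size $s$ of a set of size $m\ge s$ have a hitting set of size at most $(m/s)(1+\ln n)$.
\end{lemma}

\begin{lemma}[Limited independence~\cite{BR}]\label{L-BR}
Let $\kappa\ge4$ be even, and let $X$ be a sum of $\kappa$-wise independent variables in $[0,1]$ with $\mathbb{E}X=\mu$. Then $\Pr[|X-\mu|\ge a]\le8((\kappa\mu+\kappa^2)/a^2)^{\kappa/2}$ for every $a>0$.
\end{lemma}

We also use Hoeffding's inequality. A sum of $N$ independent variables, each confined to an interval of length $w$, exceeds its mean by $a$ or more with probability at most $\exp(-2a^2/(Nw^2))$. Finally, the lower bound needs the following construction.

\begin{lemma}[Triple systems~\cite{Be,RS}]\label{L-RS}
For every large odd $Q$ there is a system of $Qm$ triples on $3Q$ points, where $Q\cdot2^{-O(\sqrt{\log Q})}\le m\le Q$, with the following properties.
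\begin{enumerate}
\item Every point lies in $m$ triples, and two points lie together in at most one triple.
\item If each two of three distinct points lie in a common triple, then the three points form a triple.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $A\subseteq\{1,\dots,(Q-1)/2\}$ be Behrend's set with no three-term arithmetic progression, and let $m=|A|$. The points are $\{0,1,2\}\times\mathbb{Z}_Q$. The triples are $\{(0,x),(1,x+a),(2,x+2a)\}$ for $x\in\mathbb{Z}_Q$ and $a\in A$. The first property holds since $Q$ is odd. Three points as in the second property give $a+a'\equiv2a''\pmod Q$ with $a,a',a''\in A$, and this forces $a=a'=a''$.
\end{proof}

\section{Two techniques for name-independent routing}\label{S-tech}

Each technique is stated as a lemma. The first lets any vertex remember a route between any two vertices. The second lets a source look for a name within a given distance.

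\begin{lemma}[Portable pointers]\label{L-pointer}
There are tables of $\Ot(n^{1/k})$ bits with the following property. For all $x,y\in V$ there is a string of $(k/\eps)^{O(k)}\log^2n$ bits, the \emph{pointer from $x$ to $y$}, such that a message at $x$ with this string in its header reaches $y$ on a walk of length at most $(1+\eps)d(x,y)$.
\end{lemma}
\begin{proof}
{\bf Preprocessing:} Take the hierarchy of Lemma~\ref{L-bunch}. Every vertex $x$ stores its table from Lemma~\ref{L-tree} for each tree $T(w)$ with $w\in\Bun(x)$.

There are two kinds of \emph{hops}. The first crosses one edge, and is described by a port number. The second goes from $x$ to $y$, where $y\in\Bun(x)$ or $x\in\Bun(y)$. It follows $T(y)$ or $T(x)$, respectively, and is described by the name of the root and the tree label of $y$. One end of such a hop is the root, so its length is $d(x,y)$. A pointer is a list of hops.

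Assume that $\eps\le1$. Let $m=\lceil10k/\eps\rceil$, $\beta_0=1$ and $\beta_i=m(\beta_{i-1}+1)+3$.

\begin{claim}\label{C-hop}
For $0\le i<k$ and $x,y\in V$, either at most $\beta_i$ hops of total length at most $(1+10i/m)d(x,y)$ lead from $x$ to $y$, or $d(x,A_{i+1})\le2d(x,y)$.
\end{claim}
\begin{proof}
For $i=0$, either $y\in\Bun(x)$ or~\eqref{E-bunch} applies. Let $i\ge1$ and $\Delta=d(x,y)>0$. Starting at $x$, cut a shortest path to $y$ greedily into maximal segments of length at most $\Delta/m$, with a single edge between consecutive segments. A segment together with the edge after it is longer than $\Delta/m$, so there are at most $m$ segments. Call a segment \emph{good} if its first and last vertices satisfy the first alternative for $i-1$. If all segments are good, we concatenate their lists and the edges between them.

Otherwise, let $a$ be the first vertex of the first bad segment, and let $b$ be the last vertex of the last bad segment. By induction, $d(a,A_i)\le2\Delta/m$ and $d(b,A_i)\le3\Delta/m$. Put $p=p_i(a)$ and $p'=p_i(b)$, so that $d(p,p')\le d(a,b)+5\Delta/m$.

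If $p'\in\Bun(p)$, then three hops $a\to p\to p'\to b$ have total length at most $d(a,b)+10\Delta/m$. Adding the good segments before $a$ and after $b$ gives the first alternative. If $p'\notin\Bun(p)$, then by~\eqref{E-bunch},
\[
d(x,A_{i+1})\le d(x,a)+d(a,p)+d(p,p')\le\Delta+7\Delta/m\le2\Delta.\qedhere
\]
\end{proof}

\noindent{\bf Routing:} Since $A_k=\emptyset$, the first alternative always holds for $i=k-1$. Its list of hops is the pointer. The message executes the hops in order, and deletes each one on completion.
\end{proof}

From now on messages move only by following pointers. The \emph{nominal length} of a pointer from $x$ to $y$ is $d(x,y)$. We bound nominal lengths, and lose a factor $1+\eps$ at the end.

\paragraph{Directories.}
Take a rooted tree whose nodes are placed at vertices of $G$, possibly with repetitions. The length of a tree edge is the distance between the places of its ends. Suppose that every node has at most $b$ children, and let $X\subseteq V$ have at most $b$ times as many members as the tree has nodes. We sort the names of $X$ and hand them to the nodes in preorder, at most $b$ to each node. The \emph{record} of a node placed at $x$ contains:
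\begin{itemize}
\item the names handed to it, with pointers from $x$ to their owners;
\item for each child, its identifier, the first and last names in its subtree, and a pointer from $x$ to its place;
\item a pointer from $x$ to the place $c$ of the root.
\end{itemize}
A record has $\Ot(b)$ bits. It is stored at the place of its node, except for the record of the root. That record is stored by each \emph{user} $u$ of the directory, together with pointers from $u$ to $c$ and from $c$ to $u$. Nothing is stored at $c$ on behalf of the root.

A user $u$ performs a \emph{search} for a name as follows. It reads the record of the root, and puts in the header the pointer to $c$, the pointer to be followed from $c$, and the pointer from $c$ back to $u$. The message descends the tree as long as the name lies in the range of a child, and stops at a node placed at some vertex $z$. If this node has the name, the message goes to its owner. Otherwise it returns to $u$ through $c$. The search succeeds for every vertex of $X$, and we say that it \emph{covers} $X$ and all its subsets.

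Let $H$ be the largest length of a tree path from the root, and let $\rho$ be the largest distance from $c$ to the place of a node. The \emph{cost} of the search is
\begin{equation}\label{E-cost}
2d(u,c)+H+\rho .
\end{equation}
The nominal length of a failed search is at most its cost. The nominal length of a search that finds $v$ is at most its cost plus $d(u,v)$, because $d(z,v)\le\rho+d(c,u)+d(u,v)$.

\medskip
Our second technique gives every source a search for every radius. The main point is that the costs at all radii are governed by a single list of fewer than $k$ numbers. Let $\lambda_1=1/2$, and let $\lambda_i=1$ for $i\ge2$.

\begin{lemma}[Searching at all scales]\label{L-search}
Fix $0<\delta\le1$ and $\gamma>1$, and call the integer powers of $\gamma$ \emph{scales}. There is a family of directories, taking $\Ot(n^{1/k})$ bits at each vertex, with the following property. Every $u\in V$ has an integer $0\le\tau\le k-1$ and a list of at most $\tau$ scales $g_1\le g_2\le\cdots$, such that for every scale $r$ it has a search that covers $B(u,r)$ and costs at most
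\begin{equation}\label{E-search}
(8+4\delta)\sum_{i:\,g_i\le r}\lambda_ig_i+\bigl(2(k-\tau)+2\delta\bigr)r .
\end{equation}
Only $O(\log n)$ of the searches of $u$ are distinct.
\end{lemma}
\begin{proof}
Let $q=\lceil n^{1/k}\rceil$ and $\Lambda=(2k+5)/\delta$. A vertex $x$ is \emph{quiet} at scale $r$ if $|B(x,3r)|\le2|B(x,r/\Lambda)|$. A vertex $u$ is \emph{active} at $r$ if no vertex of $B(u,r)$ is quiet at $r$. All vertices are quiet at all sufficiently small and all sufficiently large scales.

\medskip\noindent{\bf Preprocessing for inactive scales:}
For each $i\ge0$ with $2^i\le n$, scan the sets $N(c,2^i)$ in nondecreasing order of radius, and keep each set that is disjoint from those already kept. For a kept set, build a $q$-ary tree of depth at most $k$, rooted at $c$, with one node at each vertex of the set. Store a directory for $N(c,2^{i+2})$ in this tree. Every vertex hosts $O(\log n)$ such nodes.

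Suppose that $u$ is not active at $r$, and let $x\in B(u,r)$ be quiet at $r$. Choose $i$ with $2^i\le|B(x,r/\Lambda)|<2^{i+1}$, so that $|B(x,3r)|<2^{i+2}$. Some kept set $N(c,2^i)$ meets $N(x,2^i)$ and has no larger radius. Its radius is therefore at most $r/\Lambda$, and $d(x,c)\le2r/\Lambda$. Hence
\[
B(u,r)\subseteq B(c,2r+2r/\Lambda)\subseteq B(x,3r).
\]
The middle ball has fewer than $2^{i+2}$ vertices, so it lies in $N(c,2^{i+2})$. We make $u$ a user of this directory. By~\eqref{E-cost} the cost is at most $2(r+2r/\Lambda)+2kr/\Lambda+r/\Lambda=(2+\delta)r$. This is within~\eqref{E-search} for every $\tau\le k-1$.

Note that $N(c,2^i)\subseteq B(u,2r)\subseteq B(x,3r)$. Fix $u$ and $i$, pick one scale for each directory of index $i$ that $u$ uses, and let $r$ be the largest scale picked. The corresponding kept sets are disjoint, and all lie in $B(u,2r)$, which has fewer than $2^{i+2}$ vertices. So there are at most three of them, and $u$ uses $O(\log n)$ directories at its inactive scales.

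\medskip\noindent{\bf Preprocessing for active scales:}
Let $\Lambda'=2\Lambda(4k\Lambda)^k$. Call $x$ \emph{busy} at $r$ if $|B(x,4r)|>2|B(x,r/\Lambda')|$. A vertex that is not quiet is busy. Thus, if $u$ is active at $r$, then all vertices of $B(u,r)$ are busy at $r$. If $x$ is busy at $r$ and at $r'\ge4\Lambda'r$, then $|B(x,4r')|>2|B(x,4r)|$. Therefore there is an integer $L=O(\log n)$ such that each vertex is busy at no more than $L$ scales.

We work in rounds. A round receives a set $U$ of $N$ sources, and serves at least half of them at all their active scales. The others are passed to the next round. The first round has $U=V$. The numbers $\tau$ and $g_i$ of a source are those of the round that serves it.

Fix a round. Let $\tau$ be the least nonnegative integer with $N\le q^{\tau+1}$. Then $\tau\le k-1$ and $N\ge q^\tau$. Let $s=\lceil q(1+\ln n)\rceil$.

\emph{Growing the trees.} We construct sets $U=U_0\supseteq U_1\supseteq\cdots$ and a forest. For each $u\in U_t$ the forest has a node $(u,t)$, placed at $u$. Let $h_t(u)$ be the length of the tree path from the root to $(u,t)$. Each node $(u,0)$ is a tree by itself, and $g_0(u)=0$.

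To process level $t$, go over the scales in increasing order. At scale $r$, a source $u\in U_t$ is \emph{available} if it is active at $r$, it has $g_t(u)\le r$, and it has not yet joined a team of level $t$. Its \emph{class} is $\lfloor h_t(u)/(\delta r)\rfloor$. Repeat the following step as long as possible.
\begin{quote}
Find a vertex $v\in V$ and $s$ available sources in $B(v,r)$ that have the same class, and whose level-$t$ nodes lie in $s$ different trees. Declare these sources a \emph{team} of level $t$ with \emph{witness} $v$, and set $g_{t+1}(u)=r$ for each of them.
\end{quote}
When no step is possible, partition the sources that are still available according to their tree and class. The parts are the \emph{groups} of level $t$ and scale $r$. Then move to the next scale.

After the last scale, let $U_{t+1}$ be the union of the teams of level $t$, and add the new nodes as follows.
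\begin{itemize}
\item If $t=0$, each team starts a new tree. Its root is placed at the witness, and the children of the root are the nodes $(u,1)$ of the members.
\item If $t\ge1$, use Lemma~\ref{L-hit} to choose a set of trees that meets every team. In each team pick a \emph{leader} $w$ such that $(w,t)$ lies in a chosen tree. Make $(w,t)$ the parent of $(u,t+1)$ for every member $u$, including $w$.
\end{itemize}
A source joins at most one team per level, so every node has at most $s$ children. In both cases the number of trees that reach level $t+1$ is at most a $1/q$ fraction of the number that reach level $t$. Hence at most $N/q^\tau\le q<s$ trees reach level $\tau$, and no team of level $\tau$ is formed. Each source thus receives at most $\tau$ scales $g_1(u)\le g_2(u)\le\cdots$.

\begin{claim}\label{C-depth}
For $u\in U_t$ we have $h_t(u)\le2t\,g_t(u)$ and $h_t(u)\le(2+\delta)\sum_{i=1}^t\lambda_ig_i(u)$.
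\end{claim}
\begin{proof}
We have $h_0(u)=0$ and $h_1(u)\le g_1(u)$. Let $u$ join a team of level $t\ge1$ with leader $w$, at scale $r=g_{t+1}(u)$. Both are within distance $r$ of the witness, so $h_{t+1}(u)\le h_t(w)+2r$. The first bound follows by induction from $g_t(w)\le r$. The second follows by induction from $h_t(w)\le h_t(u)+\delta r$, which holds since $u$ and $w$ have the same class.
\end{proof}

By the first bound, there are at most $\chi=\lfloor2k/\delta\rfloor+1$ classes at any level and scale. When the groups are formed no further team exists. So, for a given level and class, a ball $B(v,r)$ meets fewer than $s$ groups of scale $r$. Putting $\Gamma=k\chi s$, we get that
\begin{equation}\label{E-overlap}
\text{every vertex lies in $B(K,r)$ for at most $\Gamma$ groups $K$ of scale $r$.}
\end{equation}
If $u\in U$ is active at $r$, then it belongs to exactly one group of scale $r$. The level of this group is the number of indices $i\ge1$ with $g_i(u)\le r$.

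\emph{Distributing the names.} Let $\mu=\lceil2nL/N\rceil$. For each group $K$ of scale $r$, give every member an empty \emph{cell}, and go over the vertices $v\in B(K,r)$. Put $v$ in the cell of one member $u$ that has $d(u,v)\le r$ and fewer than $\mu\Gamma$ vertices in its cell. If there is no such member, skip $v$. Let $X_K$ be the union of the cells of $K$.

A source is \emph{overloaded} if one of its cells reaches size $\mu\Gamma$. A vertex is put in cells only at scales at which it is busy. By~\eqref{E-overlap}, the total size of all cells of the round is at most $nL\Gamma$. Hence at most $N/2$ sources are overloaded, and these are the sources passed to the next round. If $u\in K$ is not overloaded, then no vertex of $B(u,r)$ was skipped, and so $B(u,r)\subseteq X_K$.

Fix a scale $r$, and let $Z_u$ be the cell of $u$ at this scale. Every vertex is in at most $\Gamma$ of these cells. Thus any collection of them satisfies $|\bigcup Z_u|\ge\sum|Z_u|/\Gamma$. By Hall's theorem there are pairwise disjoint sets of \emph{helpers} $Y_u\subseteq Z_u$ with $|Y_u|=\lfloor|Z_u|/\Gamma\rfloor$. Put $j=k-\tau$. Since $n/N\le q^j$, we have $|Y_u|\le\mu\le(2Lq)^j$.

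\emph{The directory of a group.} Let $K$ have level $t$ and scale $r$. Take a copy of the union of the paths from the root to the nodes $(u,t)$, for $u\in K$. Below each $(u,t)$ add one node at each vertex of $Y_u$, using at most $j$ layers and at most $2Lq$ children per node. Since $|Z_u|\le\Gamma(|Y_u|+1)$, this tree can hold a directory for $X_K$ with $b=\max\{\Gamma,2Lq\}=\Ot(q)$. Its users are the members of $K$ that are not overloaded.

\medskip\noindent{\bf Routing:}
At an active scale $r$, a source $u$ searches the directory of its group $K$, which covers $B(u,r)$. Let $t$ be the level of $K$ and let $h=h_t(u)$. The root is within distance $h$ of $u$. Every $u'\in K$ has $h_t(u')\le h+\delta r$, and all helpers of $u'$ lie in $B(u',r)$. Therefore
\[
H\le h+\delta r+r+2(j-1)r\qquad\text{and}\qquad\rho\le h+\delta r+r .
\]
The cost~\eqref{E-cost} is at most $4h+(2j+2\delta)r$. The second bound of Claim~\ref{C-depth} now gives~\eqref{E-search}. A source is active at no more than $L$ scales, so it has $O(\log n)$ distinct searches in total.

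\medskip\noindent{\bf Storage:}
A user or a helper at scale $r$ is busy at $r$. We show that the same holds for the other hosts of records.

\begin{claim}\label{C-busy}
If a node $(x,i)$ appears in the directory of a group of scale $r$, then $x$ is busy at $r$.
\end{claim}
\begin{proof}
Let $(w_i,i),\dots,(w_t,t)$ be a tree path from $w_i=x$ to a member $w_t$ of the group. For $i\le l<t$, let $a_l$ be the scale of the level-$l$ team that contains $w_l$ and $w_{l+1}$. Let $a_t=r$. Then $a_i\le\dots\le a_t$, each $w_l$ is active at $a_l$, and $d(x,w_l)\le2ka_{l-1}$ for $l>i$.

Take the largest $l$ such that $l=i$ or $a_l\ge4k\Lambda a_{l-1}$. Then $d(x,w_l)\le a_l/(2\Lambda)$ and $a_l\le r\le(4k\Lambda)^ka_l$. It follows that
\[
B(x,r/\Lambda')\subseteq B(w_l,a_l/\Lambda)\qquad\text{and}\qquad B(w_l,3a_l)\subseteq B(x,4r).
\]
Since $w_l$ is not quiet at $a_l$, the vertex $x$ is busy at $r$.
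\end{proof}

Fix a round and a scale at which $x$ is busy. The vertex $x$ is a user of at most one directory, and it is a helper at most once. Each of its at most $k$ nodes $(x,i)$ appears in at most $k\chi$ directories, because a group is determined by its scale, tree, level and class. So $x$ stores $O(1)$ records for this round and scale. There are $O(\log n)$ rounds and at most $L$ such scales, and a record has $\Ot(q)$ bits.
\end{proof}

\section{Applications to small stretch}\label{S-small}

We begin with a short application of the first technique alone. We then show that for $k=3$ its stretch cannot be improved.

\paragraph{Stretch $7+\eps$.}
The message visits vertices whose hashed names agree with that of the destination on longer and longer prefixes. This strategy is well known~\cite{PRR,ACLRT}, and Laing~\cite{La} obtained stretch $2^k-1$ for trees. In general graphs, the scheme of~\cite{ACLRT} makes its moves with a labeled scheme, and pays the stretch of that scheme on top. Pointers remove this factor.

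\begin{theorem}\label{T-prefix}
For fixed $k\ge2$ and $\eps>0$, every weighted undirected graph has a name-independent routing scheme with stretch $2^k-1+\eps$, tables of $\Ot(n^{1/k})$ bits and headers of $O(\log^2n)$ bits. In particular, tables of $\Ot(n^{1/3})$ bits suffice for stretch $7+\eps$.
\end{theorem}
\begin{proof}
{\bf Preprocessing:} Let $q$ be the least power of two with $q\ge n^{1/k}$, and let $\kappa=2\lceil2\log_2n\rceil$. Put $N_i(x)=N(x,8\kappa q^i)$ for $1\le i<k$, and $N_k(x)=V$. As $n$ is large, $8\kappa q^{k-1}\le n\le q^k$.

Choose a $\kappa$-wise independent uniform hash function $f$ from names to strings of $k-1$ digits in base $q$. A random polynomial over a field of characteristic two gives such a function, with a description of $O(\log^2n)$ bits. We require the following for all $x$.
\begin{enumerate}
\item For $1\le i<k$, every string of $i$ digits is a prefix of $f(y)$ for some $y\in N_i(x)$.
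\item For $1\le i\le k$, every string of $i-1$ digits is a prefix of $f(y)$ for at most $16\kappa q$ vertices $y\in N_i(x)$.
\end{enumerate}
These conditions concern at most $2kn^2$ counts, each with a mean $\mu$ between $8\kappa$ and $8\kappa q$. By Lemma~\ref{L-BR} with $a=\mu$, a count falls outside $(0,2\mu)$ with probability at most $8\cdot2^{-\kappa}\le8n^{-4}$. So a suitable $f$ exists, and we fix it.

Every vertex $x$ stores $f$, its table from Lemma~\ref{L-pointer} with error $\eps/2^k$, and $k$ lists. The $i$th list contains each $y\in N_i(x)$ for which $f(y)$ and $f(x)$ agree on their first $i-1$ digits. An entry consists of the name of $y$ and a pointer from $x$ to $y$. By the second condition the lists take $\Ot(q)$ bits.

\medskip\noindent{\bf Routing:} Let $u$ be the source, let $v$ be the destination, and put $x_0=u$. At the start of step $i$ the message is at a vertex $x_{i-1}$ whose hash agrees with $f(v)$ on the first $i-1$ digits. If $v$ is in the $i$th list of $x_{i-1}$, the message follows the pointer to $v$. Otherwise $v\notin N_i(x_{i-1})$, and in particular $i<k$. By the first condition, the list contains a vertex $x_i$ whose hash agrees with $f(v)$ on the first $i$ digits. The message goes to $x_i$.

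In both cases step $i$ has nominal length at most $d(x_{i-1},v)$. By the triangle inequality $d(x_i,v)\le2d(x_{i-1},v)$. The total nominal length is therefore at most $\sum_{i=1}^k2^{i-1}d(u,v)=(2^k-1)d(u,v)$.
\end{proof}

\paragraph{Stretch below $7$.}
The lower bound allows headers of any size. As in~\cite{AGMlb}, heavy edges serve to hide the useful ports. This leaves most sources unable to use their edge to the destination. We show that a short detour must then locate the destination within three steps, and that the tables seen in these steps are too small for that.

\begin{theorem}\label{T-lower}
Every deterministic name-independent routing scheme with stretch smaller than $7$ needs a table of $\sqrt n\cdot2^{-O(\sqrt{\log n})}$ bits on some $n$-vertex graph with edge weights in $\{1,7\}$.
\end{theorem}
\begin{proof}
{\bf The graph:} Let $Q$ be the largest odd integer with $4Q^2\le n$, so that $n\le5Q^2$. Take the system of Lemma~\ref{L-RS}. The graph has a vertex for each triple and $Q$ \emph{copies} of each point, and it is padded to $n$ vertices. A triple is joined to all $3Q$ copies of its points by \emph{light} edges of weight $1$. Every other pair of vertices is joined by a \emph{heavy} edge of weight $7$. The number of light edges is $F=3Q^2m$.

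Assign the names $1,\dots,n$ uniformly at random. Independently, number the ports of each vertex uniformly at random. Suppose that for every outcome there are tables of $S\le m/400$ bits that give stretch smaller than $7$. We derive a contradiction.

For each light edge $(e,v)$, where $e$ is a triple, consider the \emph{request} from $e$ to $v$. Its route ends on first reaching $v$. The light edges form a bipartite graph, so a correct route consists of $1$, $3$ or $5$ light edges. Let $b$ be the point of $v$. Let $a$ and $c$ be the points of the first and the third vertex after $e$ on the route, where $c$ is undefined for a route of one edge. The request has \emph{type I} if $a=b$. It has \emph{type II} if $a\ne b$ and $c=b$. Otherwise it has \emph{type III}. Let $F_1,F_2,F_3$ be the numbers of requests of the three types.

Each of the following three bounds is proved by a union bound over tables. It therefore holds even though the tables depend on the names and ports.

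\medskip\noindent{\bf Type III:} We first show that such a route ends with the edge $(e,v)$. It has five edges, so write it as $e,x,e',y,e'',v$, and suppose that $e''\ne e$. The distinct points $b,c$ lie in $e''$, and $b\in e$, so $c\notin e$. Hence $a,b,c$ are distinct. The pairs $ab$, $ac$ and $bc$ lie in $e$, $e'$ and $e''$, respectively. By Lemma~\ref{L-RS}, $\{a,b,c\}$ is a triple. It shares two points with $e$, so it equals $e$, contradicting $c\notin e$. Thus $F_3$ is at most the number of distinct edges used by all the routes.

Fix the names and one of the $2^{nS}$ assignments of tables. Simulate the $F$ requests, and abort as soon as a route is seen to be incorrect. Expose the two port numbers of an edge only when it is first used. When a message leaves through an unexposed port, its edge is uniform among the unexposed edges of the current vertex. At most $3Q$ of these are light and at least $n-1-3Q\ge3Q$ are heavy. So the edge is light with probability at most $1/2$. The probability that all routes are correct and together use at least $nS+2$ edges is therefore at most $2^{-nS-2}$. By the union bound, with probability at least $3/4$ every correct assignment of tables has
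\[
F_3\le nS+1\le F/200 .
\]

\noindent{\bf Type I:} Fix the ports, a triple $e$ and a table for $e$. The first step from $e$ is now a function of the destination name. For each $i\le Q$, consider the $i$th copies of the three points of $e$. Condition on the set of their three names, for every $i$. The orders of the names within these sets are independent and uniform. The number of type I requests to the $i$th copies lies in $[0,3]$ and has mean at most $1$. By Hoeffding's inequality, $e$ has $3Q/2$ or more requests of type I with probability at most $\exp(-Q/18)$. There are at most $Q^22^S$ choices of $e$ and its table. So with probability $1-o(1)$ every correct assignment has
\[
F_1\le F/2 .
\]

\noindent{\bf Type II:} Fix the ports and a point $a$. Fix also the tables of the $Q$ copies of $a$ and of the $m$ triples through $a$. Let $e=\{a,b,b'\}$ be a triple and let $v$ be a copy of $b$. Give the request $(e,v)$ a \emph{score} as follows. If its first three edges are light and the first one leads to a copy of $a$, the score is $+1$ when the third vertex is a copy of $b$, and $-1$ when it is a copy of $b'$. In all other cases the score is $0$. Copies of $b'$ are treated symmetrically.

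A walk that starts in this way makes its first three decisions at vertices whose tables we fixed. So whether it starts in this way, and which vertex it then reaches third, depend only on $e$ and the destination name.

Pair the $i$th copy of $b$ with the $i$th copy of $b'$, for every $i$ and every triple $\{a,b,b'\}$. These $Qm$ pairs are disjoint, since two triples through $a$ share no other point. Exchanging the two names in a pair negates the sum of its two scores. Condition on the set of names in each pair. The total score is then a sum of $Qm$ independent variables in $[-2,2]$ with mean $0$. It reaches $Qm/4$ with probability at most $\exp(-Qm/128)$. There are at most $3Q\cdot2^{2QS}\le3Q\cdot2^{Qm/200}$ choices of $a$ and the tables. So with probability $1-o(1)$, for every assignment and every $a$, the total score is below $Qm/4$.

Now sum over the $3Q$ points $a$. A request has a nonzero score for at most one $a$. A request of type II scores $+1$, and a request that scores $-1$ has type III. Hence
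\[
F_2\le F_3+F/4 .
\]

For some names and ports all three bounds hold. Then $F=F_1+F_2+F_3\le F/2+F/4+F/100<F$, which is a contradiction. Thus $S>m/400=\sqrt n\cdot2^{-O(\sqrt{\log n})}$.
\end{proof}

By Theorems~\ref{T-prefix} and~\ref{T-lower}, for every $1/3\le\alpha<1/2$, the infimum of the stretch attainable with name-independent tables of size $\Ot(n^\alpha)$ is exactly $7$.

\section{Schemes for general $k$}\label{S-gen}

We now run the searches of Lemma~\ref{L-search} at geometrically growing radii. Shifting such a sequence by a random offset is a standard device in online search~\cite{KRT}. The resulting coefficients $8/\ln2$ and $8$ are the ones found in~\cite{CKLR} for unweighted graphs.

Both schemes have the following form. Fix a base $\sigma>1$ and an integer $M$, and apply Lemma~\ref{L-search} with $\gamma=\sigma^{1/M}$. For $\theta\in\{0,\dots,M-1\}$ let
\[
R_\theta=\{\sigma^{a+\theta/M}\mid a\in\mathbb{Z}\}.
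\]
The source $u$ picks $\theta$, and performs its searches for the scales of $R_\theta$ in increasing order until one succeeds. It skips any search that it has already performed. All sufficiently small scales give the same search, namely the one with $i=0$ and $c=u$. So the process has a first search, and $u$ stores it as a list of $O(\log n)$ entries for each $\theta$. The header holds $\theta$, the position in the list, the identifier of the next node and $O(1)$ pointers. No distance is ever stored.

Let $v\ne u$ be the destination and let $\Delta=d(u,v)$. Let $r^*$ be the least scale of $R_\theta$ with $r^*\ge\Delta$, so that $r^*<\sigma\Delta$. The search at $r^*$ covers $v$. Let $m_i$ be the number of scales of $R_\theta$ in $[g_i,r^*]$. By~\eqref{E-search}, the nominal length of the route is at most
\begin{equation}\label{E-total}
\Delta+(8+4\delta)\sum_i\lambda_im_ig_i+\bigl(2(k-\tau)+2\delta\bigr)\sum_{r\in R_\theta,\ r\le r^*}r .
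\end{equation}
Write $W=\sum_i\lambda_i$, where the sum is over the list of $u$. Then $W=0$ if $\tau=0$, and $W\le\tau-1/2$ otherwise.

\paragraph{Stretch $8k/\ln2-8$.}
Here every source fixes its offset during the preprocessing.

\begin{theorem}\label{T-det}
For fixed $k\ge3$, every weighted undirected graph has a deterministic name-independent routing scheme with stretch $8k/\ln2-8$, tables of $\Ot(n^{1/k})$ bits and headers of $O(\log^2n)$ bits.
\end{theorem}
\begin{proof}
{\bf Preprocessing:} Let $\sigma=2$. Let $\hat g_i$ be the least scale of $R_\theta$ with $\hat g_i\ge g_i$. As $\theta$ varies, the ratio $g_i/\hat g_i$ takes each of the values $2^{-a/M}$, for $0\le a<M$, exactly once. Its average is at most
\[
\int_0^12^{-x}\,dx+\frac1{2M}=\frac1{2\ln2}+\frac1{2M}.
\]
Hence some $\theta$ satisfies $2\sum_i\lambda_ig_i/\hat g_i\le W(1/\ln2+1/M)$. The source stores this $\theta$, which does not depend on the destination.

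\medskip\noindent{\bf Routing:} If $m_i\ge1$ then $r^*=2^{m_i-1}\hat g_i$. Since $m_i\le2^{m_i-1}$, we get $m_ig_i\le r^*g_i/\hat g_i\le2\Delta g_i/\hat g_i$. The last sum in~\eqref{E-total} equals $2r^*\le4\Delta$. With pointers of error $\eps$, the stretch is at most
\[
(1+\eps)\Bigl(1+(8+4\delta)W\bigl(\tfrac1{\ln2}+\tfrac1M\bigr)+8(k-\tau)+8\delta\Bigr).
\]
As $\eps$, $\delta$ and $1/M$ tend to $0$, this tends to $1+8W/\ln2+8(k-\tau)$. For $\tau\ge1$ the limit is at most $8(k-3/2)/\ln2+9<8k/\ln2-8.3$. For $\tau=0$ it is $8k+1$, which is also below $8k/\ln2-8.3$ when $k\ge3$. So $\eps$, $\delta$ and $M$ can be fixed, as functions of $k$ alone, to give the stated stretch.
\end{proof}

\paragraph{Expected stretch $8k-5$.}
The tables remain deterministic, and the only random choice is the offset.

\begin{theorem}\label{T-rand}
For fixed $k\ge3$, every weighted undirected graph has a name-independent routing scheme with tables of $\Ot(n^{1/k})$ bits and headers of $O(\log^2n)$ bits, in which the route from any $u$ to any $v$ has expected length at most $(8k-5)d(u,v)$.
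\end{theorem}
\begin{proof}
{\bf Preprocessing:} Let $\sigma=e$. Every source stores its lists for all $M$ offsets.

\medskip\noindent{\bf Routing:} The source picks $\theta$ uniformly at random. Each scale belongs to $R_\theta$ with probability $1/M$, and only scales below $e\Delta$ contribute to~\eqref{E-total}. If $g_i\ge e\Delta$ then $m_i=0$. Otherwise the interval $[g_i,e\Delta)$ contains at most $M\ln(e\Delta/g_i)+1$ scales. Using $\ln(ey)\le y$, we obtain
\[
\mathbb{E}[m_ig_i]\le g_i\ln(e\Delta/g_i)+g_i/M\le(1+e/M)\Delta .
\]
The expectation of the last sum in~\eqref{E-total} is at most
\[
\frac1M\cdot\frac{e\Delta}{1-e^{-1/M}}\le(1+1/M)e\Delta .
\]
As $\eps$, $\delta$ and $1/M$ tend to $0$, the bound on the expected stretch tends to $1+8W+2e(k-\tau)$. For $\tau\ge1$ this is at most $8k-11+2e<8k-5.5$. For $\tau=0$ it is $2ek+1$, which is also below $8k-5.5$ when $k\ge3$. We fix the parameters as in the proof of Theorem~\ref{T-det}.
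\end{proof}

\end{document}
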